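\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\f}{\mathbf f}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Multilinear singular integrals with $L\log L$ kernels]{Multilinear singular integrals with $L\log L$ kernels and the compactness of their commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theorems of Calder\'on--Zygmund and of Seeger on homogeneous singular integrals with $L\log L$ kernels are proved for $m$-linear operators and their maximal truncations, in every dimension. For bounded kernels, the weak type estimate is shown to hold exactly when at most one input lies in $L^1$. In particular, the bound $L^1\times L^1\to L^{1/2,\infty}$ is false. Boundedness and compactness of the commutators are characterized by $BMO$ and $CMO$ for kernels in $L(\log L)^2$, and the exponent $2$ is optimal in dimension at least two.
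\end{abstract}

\maketitle

\section{Introduction}

This article has two goals. One is to bound multilinear homogeneous singular integrals, including at the weak type end-points, under the same size condition as the linear ones. The other is to identify the symbols whose commutators with these operators are compact, with no smoothness required of the kernel. The terminology is fixed in Section 2.

We first recall the background. Coifman, Rochberg and Weiss \cite{CRW} and Uchiyama \cite{U} showed that $BMO$ and $CMO$ govern, respectively, the boundedness and the compactness of commutators of linear singular integrals. B\'enyi and Torres \cite{BT} proved that $CMO$ symbols also give compact bilinear commutators. Chaffee and Torres \cite{CT} proved the converse for bilinear fractional integrals and left open the singular case, where the kernel changes sign. That case was treated for a class of smooth homogeneous kernels in \cite{CCHTW}; see \cite{COY,HL,Oi} for later developments. For rough kernels the main obstacle comes earlier, in the boundedness of the operator itself.

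Let $\Omega$ be the restriction of the kernel to the unit sphere. In the linear case, Calder\'on and Zygmund \cite{CZ} obtained $L^p$ bounds for $\Omega\in L\log L$, which is the optimal size condition \cite{WZ}. Following work of Christ and Rubio de Francia \cite{CR} and others, Seeger \cite{Se} proved the weak type $(1,1)$ under the same condition, and Lai \cite{Lai} extended this to the maximal truncations. Hu \cite{Hu} bounded the commutators for $\Omega\in L(\log L)^2$.

The multilinear operators go back to Coifman and Meyer \cite{CM}, and for smooth $\Omega$ they fall under the theory of Grafakos and Torres \cite{GT}. For bilinear operators on the line, some rough kernels can be handled through the bilinear Hilbert transform \cite{DGHST}. In general dimension, Grafakos, He and Honz\'ik \cite{GHH} treated bounded and square integrable $\Omega$. After further work, including \cite{GHS,GHHP}, Dosidis and Slav\'ikov\'a \cite{DS} found the optimal open range of exponents for $\Omega\in L^q$, $q>1$. Maximal truncations are studied in \cite{BH,Pa}. The closest result to ours that we know is due to Dosidis, Park and Slav\'ikov\'a \cite{DPS}. It covers bilinear operators with $\Omega\in L(\log L)^a$, for an exponent $a>1$ depending on the Lebesgue spaces.

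Theorem \ref{LlogL} reaches $L\log L$ for every degree of multilinearity, and gives the multilinear form of the theorems of Seeger and Lai. Theorem \ref{endpoints} determines all the weak type estimates for bounded kernels. It shows that the estimate $L^1\times\dots\times L^1\to L^{1/m,\infty}$, which is basic in the smooth theory, fails for a continuous $\Omega$. Theorem \ref{commutators} is the singular counterpart of the unweighted characterization in \cite{CT}, for $\Omega\in L(\log L)^2$. We do not treat odd integrable kernels or kernels in the Hardy space of the sphere.

Two observations drive the proofs. First, a band of $k$ consecutive dyadic frequencies of the kernel costs only a factor $k$ if it is estimated as a whole. Second, a dyadic piece of a bounded homogeneous kernel is close, when tested on products, to a short sum of products of functions $\omega(v/|v|)|v|^{i\tau}$ on $\R^n$. This reduces the end-point problem to a linear estimate, which we prove uniformly in $\tau$.

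\section{Definitions and preliminaries}

Throughout, $m\ge2$, $n\ge1$, $\f=(f_1,\dots,f_m)$ and $\frac1p=\frac1{p_1}+\dots+\frac1{p_m}$. As in \cite{GT}, entries with $p_i=\infty$ are taken to have compact support. Points of $\R^{mn}$ are written $u=(u_1,\dots,u_m)$, and $\Sp$ is the unit sphere of $\R^{mn}$ with normalized measure. Implicit constants depend only on $m$, $n$ and the exponents, unless stated otherwise. We write $M$ for the Hardy--Littlewood maximal operator and $\ell(Q)$ for the side of a cube. If $Q$ is dyadic, we put $\ell(Q)=2^{l_Q}$.

For $\Omega\in L^1(\Sp)$ let $K(u)=\Omega(u/|u|)|u|^{-mn}$. When $\Omega$ has mean zero, set
$$T_\Omega(\f)(x)=\lim_{\eps\to0,\ R\to\infty}\int_{\eps<|u|<R}K(u)\prod_{i=1}^mf_i(x-u_i)\,du,$$
and let $T^*_\Omega(\f)(x)$ be the supremum of the moduli of these integrals. The commutator in the first entry is
$$[b,T_\Omega]_1(\f)=T_\Omega(bf_1,f_2,\dots,f_m)-b\,T_\Omega(\f);$$
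the other entries are symmetric. A multilinear operator is \emph{compact} if the image of the product of the unit balls is relatively compact. Norm limits of compact operators are compact.

Let $b_Q$ be the mean of $b$ on $Q$, and let $O(b,Q)=(|b-b_Q|)_Q$. Thus $\|b\|_{BMO}=\sup_QO(b,Q)$, and $CMO$ is the closure of $C_c^\infty$ in $BMO$. By \cite{U}, a function $b\in BMO$ belongs to $CMO$ exactly when $O(b,P_j)\to0$ for every sequence of cubes such that
\begin{equation}\label{cmo}
\ell(P_j)\to0,\quad\text{or}\quad\ell(P_j)\to\infty,\quad\text{or}\quad P_j=P+x_j\text{ with }|x_j|\to\infty.
\end{equation}

For a kernel $L$ on $\R^d$ and $l\in\Z$, put $L_l(u)=2^{-ld}L(2^{-l}u)$. If $d=mn$, put
$$L[\f](x)=\int L(u)\prod_if_i(x-u_i)\,du,\qquad L^\natural[\f]=\sup_{l_0\le l_1}\Big|\sum_{l=l_0}^{l_1}L_l[\f]\Big|.$$
By monotone convergence, when estimating $L^\natural$ we may restrict $l$ to a finite interval, provided the bounds do not depend on it. We do so without further comment.

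Fix $0\le\varphi\in C_c^\infty((\frac12,2))$ with $\sum_l\varphi(2^{-l}r)=1$ for $r>0$. Let $H=H^\Omega=K\varphi(|\cdot|)$, so that $K=\sum_lH_l$. A sharp truncation of $K$ differs from a smooth one on a bounded number of dyadic shells. Hence, with $\Omega'=|\Omega|-\|\Omega\|_1$,
\begin{equation}\label{sharp}
T^*_\Omega(\f)\lesssim(H^\Omega)^\natural[\f]+(H^{\Omega'})^\natural[|f_1|,\dots,|f_m|]+\|\Omega\|_1\prod_iMf_i.
\end{equation}
Since $\Omega'$ has mean zero, it will be enough to estimate $H^\natural$.

We use three known results.
\begin{enumerate}[(A)]
\item (Carleson embedding.) If $a_Q\ge0$ and $\sum_{Q\subset R}a_Q\le A|R|$ for all dyadic $R$, then $\sum_Qa_Q\inf_Q(Mf)^2\lesssim A\|f\|_2^2$.
\item (See \cite{RRT}.) Suppose that a linear integral operator, with values in a Banach space, has $L^2$ norm at most $A$, and that its kernel satisfies H\"ormander's condition in both variables with constant $A$. Then its $L^q$ norm is at most $C_{n,q}A$ for $1<q<\infty$.
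\item (See \cite{LOPTT}.) Let $1<p_i<\infty$. Suppose that $|N(u)|+|u||\nabla N(u)|\le A|u|^{-mn}$ and that $N[\cdot]:\prod L^{p_i}\to L^p$ has norm at most $A$. If $w\in A_{p_1}$, then its norm from $L^{p_1}(w)\times L^{p_2}\times\dots\times L^{p_m}$ to $L^p(w^{p/p_1})$ is at most $CA$. Here $C$ depends on $w$ only through an upper bound for $[w]_{A_{p_1}}$.
\end{enumerate}

The following inequality will be needed twice. Related criteria appear in \cite{GHS,GHHP}.

\begin{lemma}\label{young}
Let $Z$ be $\R^n$, or a discrete subgroup of $\R$ with counting measure. If $d\ge2$ and $\sigma\in Z$, then
$$\int_{\tau_1+\dots+\tau_d=\sigma}|w(\tau)|\prod_{i=1}^d|a_i(\tau_i)|\,d\tau_1\cdots d\tau_{d-1}\le\|w\|_2^{\frac{d-2}{d-1}}\|w\|_\infty^{\frac1{d-1}}\prod_{i=1}^d\|a_i\|_2,$$
where the norms of $w$ are taken on the domain of integration.
\end{lemma}

\begin{proof}
Let $r=2(d-1)/d$. Young's inequality bounds the convolution of the functions $|a_i|^r$ by the product of their $L^{d/(d-1)}$ norms. So $\prod a_i(\tau_i)$ has $L^r$ norm at most $\prod\|a_i\|_2$ on the domain. Apply H\"older's inequality, noting that $2/r'=(d-2)/(d-1)$.
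\end{proof}

We next estimate a whole band of frequencies at once. Frequencies are grouped for a similar purpose in the linear paper \cite{HRT}, and the device of freezing all but two entries is used in \cite{CJ}.

Put $w_Q(x)=(1+\dist(x,Q)/\ell(Q))^{-n-1}$. We consider the conditions
\begin{equation}\label{condA}
\int|L(u)|(1+|u|)^{m(n+1)}\,du\le A
\end{equation}
and, for all distinct $c,d\in\{0,\dots,m\}$,
\begin{equation}\label{condB}
\Big|\int f_0\,L[\f]\Big|\le B\sum_{l_Q=0}\|w_Qf_c\|_2\|w_Qf_d\|_2\prod_{i\ne c,d}\|w_Qf_i\|_\infty.
\end{equation}
Since $w_Q(x-u_i)\ge(1+|u|)^{-n-1}$ for $x\in Q$, condition \eqref{condA} implies \eqref{condB} with $B=A$. By scaling, \eqref{condB} also holds for $L_l$, with the sum taken over $l_Q=l$.

\begin{lemma}\label{band}
Let $k\ge1$ be an integer and $2^{-k}A\le B\le A$. Suppose that $L$ satisfies \eqref{condA} and \eqref{condB}, and that $\widehat L$ is supported in $\{1\le|\xi|\le2^{k+1}\}$. If $1<p_i\le\infty$ and $1\le p<\infty$, then
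\begin{equation}\label{band1}
\|L^\natural[\f]\|_p\lesssim kA^{1-\vartheta}B^\vartheta\prod_i\|f_i\|_{p_i},
\end{equation}
where $\vartheta\in(0,1)$ depends only on the exponents. If moreover all $p_i$ are finite, $b$ is real and bounded, and $U=\sum_lL_l[\cdot]$ is a sum over a finite interval, then
\begin{equation}\label{band2}
\|[b,U]_1(\f)\|_p\lesssim k^2A^{1-\vartheta}B^\vartheta\|b\|_{BMO}\prod_i\|f_i\|_{p_i}.
\end{equation}
\end{lemma}

\begin{proof}
We may take all entries bounded with compact support. Given a measurable choice of scale $l(x)$, put $f_0^l=f_0\chi_{\{x:\,l(x)\le l\}}$, and put $f_i^l=f_i$ for $i\ge1$. For \eqref{band1} it suffices to bound
$$\Lambda=\sum_l\int f_0^l\,L_l[\f]$$
uniformly in $l(\cdot)$, where $f_0\in L^{p_0}$ and $p_0=p'$.

\emph{Step 1: two of $p_0,\dots,p_m$ equal $2$.} Let $\phi$ be smooth, real and even, with $\phi(\xi)=1$ for $|\xi|\le(4m^2)^{-1}$ and $\phi(\xi)=0$ for $|\xi|\ge(2m^2)^{-1}$. Let $S_l$ be the multiplier $\phi(2^l\xi)$ on $\R^n$. Choose $k'=k+C_m$ so that $\phi(2^{-k'}\xi)=1$ for $|\xi|\le m2^{k+1}$, and put $D_l=S_{l-k'}-S_l$.

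Within one residue class of $l$ modulo $k'+2$, functions $D_lF_l$ have disjoint spectra. For $l_0$ in the class, their sum over $l\ge l_0$ is obtained by applying $S_{l_0-k'-1}$ to their full sum. The maximal theorem, followed by Cauchy--Schwarz over the classes, gives
$$\Big\|\sup_{l_0}\Big|\sum_{l\ge l_0}D_lF_l\Big|\Big\|_2^2\lesssim k\sum_l\|F_l\|_2^2.$$
By duality, and because $\sum_{l_Q=l}w_Q^2\lesssim1$, we have for $0\le i\le m$
\begin{equation}\label{square}
\sum_Q\|w_QD_{l_Q}f_i^{l_Q}\|_2^2\lesssim k\|f_i\|_2^2.
\end{equation}
Also, for every dyadic cube $R$,
\begin{equation}\label{carleson}
\sum_{Q\subset R}\|w_QD_{l_Q}f_i^{l_Q}\|_2^2\lesssim k|R|\,\|f_i\|_\infty^2.
\end{equation}
Indeed, \eqref{square} handles $f_i\chi_{3R}$. If $|g|\le1$ and $g=0$ on $3R$, then $|D_{l_Q}g|\lesssim\ell(Q)/\ell(R)$ on $2R$, and $|D_{l_Q}g|\lesssim1$ everywhere. Thus $\|w_QD_{l_Q}g\|_2^2\lesssim|Q|\ell(Q)/\ell(R)$, which sums to $O(|R|)$.

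In the $l$-th term of $\Lambda$ we can replace each $f_i^l$ by $S_lf_i^l+D_lf_i^l$. Expand, and let $I$ be the set of entries that carry $D_l$. The frequencies of the $m+1$ entries add up to zero. So if $|I|\le1$, then $|(\xi_1,\dots,\xi_m)|<2^{-l}$ and the term vanishes.

Suppose that $|I|\ge2$, that $p_c=p_d=2$, and that the other entries are bounded by $1$. Choose distinct $c',d'\in I$, with $c'=c$ if $c\in I$ and $d'=d$ if $d\in I$. Use \eqref{condB} for the pair $c',d'$, together with $\|w_QS_{l_Q}f\|_\infty\lesssim\inf_QMf$. The terms of type $I$ contribute at most $CB\sum_Q\alpha_{c,Q}\alpha_{d,Q}$, where
$$\alpha_{c,Q}=\begin{cases}\|w_QD_{l_Q}f_c^{l_Q}\|_2,&c\in I,\\ \|w_QD_{l_Q}f_{c'}^{l_Q}\|_2\,\inf_QMf_c,&c\notin I,\end{cases}$$
and similarly for $d$. In the second case $c'\notin\{c,d\}$. Hence $\sum_Q\alpha_{c,Q}^2\lesssim k\|f_c\|_2^2$, by \eqref{square} in the first case and by \eqref{carleson} and (A) in the second. We conclude that
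\begin{equation}\label{midpoint}
|\Lambda|\lesssim kB\|f_c\|_2\|f_d\|_2\prod_{i\ne c,d}\|f_i\|_\infty.
\end{equation}

\emph{Step 2: the other exponents.} Freeze the entries other than $f_c,f_d$, bounded by $1$. If $c,d\ge1$, then $\Lambda$ is the form of a linear operator. If $c=0$, consider instead the $\ell^\infty$-valued operator $f_d\mapsto(\sum_{l\ge l_0}L_l[\f])_{l_0}$. In both cases \eqref{midpoint} gives an $L^2$ bound.

Moving one of the points $x,y_1,\dots,y_m$ by $h$ moves $u=(x-y_1,\dots,x-y_m)$ by $O(|h|)$. If that point is more than $2|h|$ away from another of the points, both values of $u$ have length at least $|h|/2$. Since $\|\nabla L\|_1\lesssim2^kA$, the H\"ormander integrals are at most
$$CA\sum_l\min\{2^{k-l}|h|,\,1,\,2^l/|h|\}\lesssim kA.$$
By (B), $\Lambda$ has norm $O(kA)$ whenever $(1/p_0,\dots,1/p_m)$ lies on an open edge of the simplex $\sum1/p_i=1$. Any point of the simplex other than a vertex is a convex combination of such points, with a positive weight $\vartheta$ on the midpoint of an edge. Multilinear interpolation with \eqref{midpoint} gives \eqref{band1}.

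\emph{Step 3: the commutator.} We use the conjugation method of \cite{CRW}. Normalize $b$ and $f_0,\dots,f_m$ to have norm one, put $N=kA^{1-\vartheta}B^\vartheta$, and let
$$F(z)=\int f_0\,e^{-zb}\,U(e^{zb}f_1,f_2,\dots,f_m).$$
This is an entire function, bounded on vertical strips, and $|F|\lesssim N$ on the imaginary axis.

By \eqref{condA} and the support of $\widehat L$, we have $|L(u)|+|\nabla L(u)|\lesssim2^{Ck}A(1+|u|)^{-mn-2}$. So (C) applies to $U$ with constant $C2^{Ck}A$. By the John--Nirenberg inequality, the weights $e^{\pm t_0p_1b}$ have bounded $A_{p_1}$ constants for some fixed $t_0>0$. As $A\le2^kN$, we get $|F|\lesssim2^{Ck}N$ on $\operatorname{Re}z=\pm t_0$. The three lines theorem gives $|F|\lesssim N$ for $|z|\le t_0/k$. Therefore $|F'(0)|\lesssim kN$, which is \eqref{band2}.
\end{proof}

We turn to the tools for the end-point estimates. A \emph{profile} is a function on $\R^n$ of the form
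$$\psi(v)=\omega(v/|v|)\,|v|^{i\tau}\,\zeta(\log|v|),$$
where $|\omega|\le1$, $\tau\in\R$, and $\zeta\in C_c^\infty((-\infty,3))$ satisfies $|\zeta^{(j)}|\le C_j$ for a fixed sequence of constants. No bound is imposed on $\tau$. Define $G(v)=H(v_1,v_1-v_2,\dots,v_1-v_m)$, so that
\begin{equation}\label{HG}
H(x-y_1,\dots,x-y_m)=G(x-y_1,\,y_2-y_1,\dots,y_m-y_1).
\end{equation}
The greedy step in the next proof is that of the weak regularity lemma of Frieze and Kannan \cite{FK}.

\begin{lemma}\label{separation}
There is $C_0=C_0(m)\ge1$ with the following property. If $|\Omega|\le1$ and $0<\eps<1$, then
$$G(v)=\sum_\nu c_\nu\prod_{i=1}^m\psi^{\nu,i}(v_i)+E(v),$$
where the sum is finite, the $\psi^{\nu,i}$ are profiles, $\sum|c_\nu|\lesssim\eps^{-C_0}$, and
\begin{equation}\label{cut}
\Big|\int E(v)\prod_ih_i(v_i)\,dv\Big|\lesssim\eps\prod_i\|h_i\|_\infty.
\end{equation}
\end{lemma}

\begin{proof}
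Write $v_i=e^{t_i}\theta_i$ with $\theta_i\in S^{n-1}$. Let $J=(\log\eps-1,3)$. Choose $\zeta\in C_c^\infty(J)$ with $0\le\zeta\le1$, equal to $1$ on $[\log\eps,2]$, and with derivatives bounded independently of $\eps$. Put $G'=G\prod\zeta(t_i)$. Since $G$ is bounded and supported where all $|v_i|\le4$, the function $G-G'\prod\zeta(t_i)$ has $L^1(\R^{mn})$ norm $O(\eps)$.

Give $J$ and $S^{n-1}$ their normalized measures, and expand
$$G'=\sum_{\tau\in Z^m}G^\tau(\theta_1,\dots,\theta_m)\,e^{i\tau\cdot t},\qquad Z=\tfrac{2\pi}{|J|}\Z.$$
The factor $\Omega$ is unchanged when all the $t_i$ are shifted by the same amount. So $(\partial_{t_1}+\dots+\partial_{t_m})G'$ is bounded, and with $\sigma(\tau)=\tau_1+\dots+\tau_m$ we get
\begin{equation}\label{mellin}
\sum_\tau(1+|\sigma(\tau)|^2)\|G^\tau\|_2^2\lesssim1.
\end{equation}

Let $\eta>0$, fix $\tau$, and start from $G^\tau$. Whenever the current function has an inner product $c$, with $|c|>\eta$, against a product $\prod\omega_i(\theta_i)$ of unit vectors of $L^2(S^{n-1})$, subtract $c$ times that product. Each step lowers the squared norm by $|c|^2\ge\eta|c|$. By \eqref{mellin}, there are finitely many steps over all $\tau$, and their coefficients satisfy $\sum|c|\lesssim1/\eta$. Every inner product of the remainder $E^\tau$ with a product of unit vectors is at most $w(\tau)=\min\{\eta,\|G^\tau\|_2\}$ in modulus.

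Let $|h_i|\le1$. Let $a_i(\tau_i)$ be the $L^2(S^{n-1})$ norm of the Fourier coefficient at $-\tau_i$ of $|J|\zeta(t)e^{nt}h_i(e^t\theta)$. Then $\|a_i\|_{\ell^2}\lesssim|J|\lesssim1/\eps$. The integral of $\prod\zeta(t_i)\sum_\tau E^\tau e^{i\tau\cdot t}$ against $\prod h_i(v_i)\,dv$ is bounded by a constant times $\sum_\tau w(\tau)\prod a_i(\tau_i)$.

Let $R\ge1$. On $|\sigma(\tau)|>R$ use Cauchy--Schwarz and \eqref{mellin}. For each of the $O(R|J|)$ remaining values of $\sigma$ use Lemma \ref{young} with $d=m$. This bounds the sum by
$$C\big(R^{-1}+R|J|\eta^{1/(m-1)}\big)|J|^m,$$
which is $O(\eps)$ for $R=\eps^{-m-1}$ and $\eta=\eps^{(2m+3)(m-1)}$.

Finally, in the subtracted products replace each $\omega_i$ by $\omega_i\chi_{\{|\omega_i|\le1/(\eps\eta)\}}$. This changes $\omega_i$ by at most $\eps\eta$ in $L^1$, and so changes the whole sum, multiplied by $\prod\zeta(t_i)$, by $O(\eps)$ in $L^1(\R^{mn})$. After normalization the factors are profiles, and $\sum|c_\nu|\lesssim\eta^{-1}(\eps\eta)^{-m}$.
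\end{proof}

Write $\osc_QF=\sup_{y,y'\in Q}|F(y)-F(y')|$. The next proof follows the microlocal idea of Seeger \cite{Se}. The uniformity in $\tau$ is what we need to add.

\begin{lemma}\label{oscillation}
If $\psi$ is a profile, $s\ge1$ is an integer, and $\mathcal Q$ is a family of disjoint dyadic cubes, then
$$\sum_{Q\in\mathcal Q}|Q|\big(\osc_Q(\psi_{l_Q+s}*h)\big)^2\lesssim2^{-s/5}\|h\|_2^2.$$
\end{lemma}

\begin{proof}
Let $\rho=2^{-s/4}$. A smooth partition of unity at scale $\rho$ gives $\psi=\sum_c\psi^c$. Here $c$ runs over $O(\rho^{-n})$ points of $\rho\Z^n$ with $|c|\lesssim1$, and $\psi^c$ is supported in $c+[-\rho,\rho]^n$. Define
$$\Gamma_c=\{\xi:|c\cdot\xi|\le3n\rho|\xi|\},\qquad\Gamma'_c=\{\xi:|c\cdot\xi-\tau|\le2n\rho|\xi|\}\setminus\Gamma_c.$$
For fixed $\xi\ne0$, each condition confines $c$ to a slab of width $O(\rho)$. So $\xi$ belongs to $O(\rho^{1-n})$ of these sets. Moreover $\rho|\xi|\le|\tau|\lesssim|\xi|$ on $\Gamma_c'$. Hence $2^l\xi\in\bigcup_c\Gamma'_c$ for only $O(s)$ values of $l$. Write
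\begin{equation}\label{three}
\widehat\psi=\sum_c\chi_{\Gamma_c}\widehat{\psi^c}+\sum_c\chi_{\Gamma'_c}\widehat{\psi^c}+r.
\end{equation}

We start with $r$. In the coordinates $v=e^t\theta$, the integral $\widehat{\psi^c}(\xi)=\int\psi^c(v)e^{-iv\cdot\xi}dv$ has phase $\tau t-e^t\theta\cdot\xi$. For $\xi\notin\Gamma_c\cup\Gamma_c'$, the $t$-derivative of the phase has modulus $|\tau-v\cdot\xi|\ge\rho|\xi|$ on the support. Its higher derivatives are $O(|\xi|)$, and each $t$-derivative of the amplitude costs $\rho^{-1}$. Integration by parts in $t$ gives $|\widehat{\psi^c}(\xi)|\lesssim\rho^n(1+\rho^2|\xi|)^{-n-1}$. Thus $|r(\xi)|\lesssim(1+\rho^2|\xi|)^{-n-1}$.

The Sobolev and Poincar\'e inequalities give $|Q|(\osc_QF)^2\lesssim\sum_{j=1}^n\ell(Q)^{2j}\int_Q|\nabla^jF|^2$. So the contribution of $r$ is at most
$$C\sum_{j=1}^n\sum_l\int|2^{l-s}\xi|^{2j}|r(2^l\xi)|^2|\widehat h(\xi)|^2d\xi\lesssim\sum_{j=1}^n(2^{-s}\rho^{-2})^{2j}\|h\|_2^2\lesssim2^{-s}\|h\|_2^2.$$

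For the other two terms we bound the oscillation by twice the supremum. Let $\mathcal A_l^cF(x)$ be the mean of $|F|$ on the ball $B(x-2^lc,2n\rho2^l)$. If $l=l_Q+s$ and $x\in Q$, then $\sup_Q|\psi^c_l*F|\lesssim\rho^n\mathcal A^c_lF(x)$. Therefore
\begin{equation}\label{CS}
|Q|\sup_Q\Big|\sum_c\psi_l^c*F_c\Big|^2\lesssim\rho^n\sum_c\int_Q(\mathcal A_l^cF_c)^2.
\end{equation}
We also have $\|\sup_l\mathcal A_l^cF\|_2^2\lesssim s\|F\|_2^2$. To see this, let $\gamma^t$ be the normalized Gaussian of width $t$. Then
$$\mathcal A_l^cF(x)\lesssim MF(x)+\big|(\gamma^{\rho2^l}-\gamma^{2^l})*|F|\,(x-2^lc)\big|,$$
and by Plancherel the squared $L^2$ norms of the last terms add up to $O(s)\|F\|_2^2$.

Let $P_c$ and $P'_{c,l}$ be the Fourier projections onto $\Gamma_c$ and $2^{-l}\Gamma_c'$. The cone $\Gamma_c$ is invariant under dilations. By \eqref{CS} and the disjointness of the cubes, the first two terms of \eqref{three} contribute at most a constant times
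$$\rho^n\sum_c\Big(s\|P_ch\|_2^2+\sum_l\|P'_{c,l}h\|_2^2\Big)\lesssim s\rho\|h\|_2^2.\qedhere$$
\end{proof}

We can now estimate the bad part of a Calder\'on--Zygmund decomposition. The use of the Rademacher--Menshov argument at the end of the proof comes from Krause and Lacey \cite{KL} and Lai \cite{Lai}.

\begin{lemma}\label{bad}
There is $\delta=\delta(m)>0$ with the following property. Let $\Omega$ and $g_2,\dots,g_m$ be bounded by $1$, with no cancellation assumed. Let $\mathcal Q$ be a family of disjoint dyadic cubes of finite total measure. Let $\beta_Q$ be supported in $Q$, with $\int\beta_Q=0$ and $\|\beta_Q\|_1\le|Q|$. Then, for every integer $s\ge1$, the function
$$W_s=\sup_{l_0\le l_1}\Big|\sum_{l_0\le l_Q\le l_1}H_{l_Q+s}[\beta_Q,g_2,\dots,g_m]\Big|$$
satisfies $|\{W_s>2^{-\delta s}\}|\lesssim2^{-\delta s}\sum_Q|Q|$. The same holds with $\beta_Q$ in any other entry.
\end{lemma}

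\begin{proof}
The series converges absolutely in $L^1$, so we may take $\mathcal Q$ finite. Apply Lemma \ref{separation} with $\eps=2^{-s/(20C_0)}$. By \eqref{HG} and \eqref{cut},
$$H_{l_Q+s}[\beta_Q,g_2,\dots,g_m]=\Psi_Q+E_Q,\qquad\|E_Q\|_1\lesssim\eps|Q|,$$
where $\Psi_Q$ comes from the products of profiles. We claim that for every $\mathcal Q'\subset\mathcal Q$,
\begin{equation}\label{L2}
\Big\|\sum_{Q\in\mathcal Q'}\Psi_Q\Big\|_2^2\lesssim2^{-s/10}\sum_{Q\in\mathcal Q'}|Q|.
\end{equation}

Consider one product $\prod\psi^i(v_i)$, and test against $g_1\in L^2$. The cube $Q$ contributes $\int\beta_Q\prod_{i=1}^mF_{i,Q}$, where $F_{i,Q}(y)=\int\psi^i_{l_Q+s}(z-y)g_i(z)\,dz$. Let $Q^{(s)}$ be the dyadic ancestor of $Q$ with side $2^s\ell(Q)$. On $Q$ we have $|F_{1,Q}|\lesssim\inf_{Q^{(s)}}Mg_1$, and $|F_{i,Q}|\lesssim1$ for $i\ge2$. Since $\beta_Q$ has mean zero, the contribution is at most a constant times
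$$|Q|\Big(\osc_QF_{1,Q}+\inf_{Q^{(s)}}Mg_1\sum_{i\ge2}\osc_QF_{i,Q}\Big).$$
The reflection of a profile is a profile, so Lemma \ref{oscillation} gives
$$\sum_Q|Q|(\osc_QF_{1,Q})^2\lesssim2^{-s/5}\|g_1\|_2^2.$$
If $Q^{(s)}\subset R$, then on $Q$ the function $F_{i,Q}$ depends only on the values of $g_i$ in a fixed dilate of $R$. The same lemma therefore gives, for $i\ge2$,
$$\sum_{Q^{(s)}\subset R}|Q|(\osc_QF_{i,Q})^2\lesssim2^{-s/5}|R|.$$
By (A) and Cauchy--Schwarz, the contributions of the cubes in $\mathcal Q'$ add up to at most $C2^{-s/10}(\sum_{\mathcal Q'}|Q|)^{1/2}\|g_1\|_2$. Since $\sum|c_\nu|\lesssim2^{s/20}$, this proves \eqref{L2}.

The support of $\Psi_Q$ lies in a cube $\widehat Q$ of side $2^{s+8}\ell(Q)$ from one of the $3^n$ shifted dyadic grids. We treat each grid separately. Let $d(Q)$ be the number of distinct cubes $\widehat{Q'}$ of that grid which contain $\widehat Q$. The cubes $\widehat Q$ containing a given point form a chain. So, at that point, a restriction $l_0\le l_Q\le l_1$ amounts to restricting $d(Q)$ to an interval.

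Outside a set of measure $O(2^{-ns}\sum|Q|)$ we have $\sum\chi_{\widehat Q}\le2^{2ns}$, and there only the values $d(Q)\le2^{2ns}$ occur. Every interval in $\{1,\dots,2^{2ns}\}$ is a disjoint union of $O(s)$ dyadic blocks, and every integer lies in $O(s)$ blocks. Apply \eqref{L2} to each block. Off the exceptional set, the maximal sum of the $\Psi_Q$ then has squared $L^2$ norm $O(s^22^{-s/10}\sum|Q|)$. Altogether,
$$|\{W_s>2^{-\delta s}\}|\lesssim\big(2^{\delta s}\eps+2^{-ns}+s^22^{2\delta s-s/10}\big)\sum_Q|Q|,$$
and we can take $\delta=1/(40C_0)$. The last assertion follows by permuting the variables of $\Omega$.
\end{proof}

\section{Main results}

\begin{theorem}\label{LlogL}
Let $\Omega\in L\log L(\Sp)$ have mean zero.
\begin{enumerate}[{\rm (i)}]
\item If $1<p_1,\dots,p_m\le\infty$ and $1\le p<\infty$, then
$$\|T^*_\Omega(\f)\|_{L^p}\lesssim\|\Omega\|_{L\log L}\prod_i\|f_i\|_{p_i}.$$
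\item For each $j$,
$$\|T^*_\Omega(\f)\|_{L^{1,\infty}}\lesssim\|\Omega\|_{L\log L}\|f_j\|_1\prod_{i\ne j}\|f_i\|_\infty.$$
\end{enumerate}
In both cases the limit defining $T_\Omega(\f)$ exists almost everywhere.
\end{theorem}

\begin{proof}
By \eqref{sharp} it suffices to estimate $H^\natural$. We prove (i) first for bounded $\Omega$. Let $\Phi$ be smooth on $\R^{mn}$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Define
$$\widehat{L^j}(\xi)=\widehat H(\xi)\big(\Phi(2^{-j}\xi)-\Phi(2^{1-j}\xi)\big).$$
Since $\int H=0$, we have $H=\sum_{j\in\Z}L^j$ in $L^1$. Fix $k\ge1$. We apply Lemma \ref{band} to three kinds of pieces.

The kernel $L^1+\dots+L^k$ is the difference of two mollifications of $H$. It satisfies the hypotheses with $A=B=C\|\Omega\|_1$.

For $j\le0$, consider the dyadic dilate of $L^j$ whose Fourier transform is $\widehat{L^j}(2^{j-1}\xi)$. We have $\widehat H(0)=0$, and each derivative of $\widehat H$ is $O(\|\Omega\|_1)$. So this dilate satisfies the hypotheses with $k=1$ and $A=B=C2^j\|\Omega\|_1$.

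For $j>k$, integration along rays gives
$$|\widehat H(\xi)|\lesssim\|\Omega\|_\infty\int_\Sp(1+|\xi\cdot\theta|)^{-1}d\theta\lesssim\|\Omega\|_\infty|\xi|^{-1/2},$$
while $\|\widehat H\|_2\lesssim\|\Omega\|_\infty$. Lemma \ref{young} with $d=m+1$ yields
$$\Big|\int f_0\,L^j[\f]\Big|\lesssim2^{-j/(2m)}\|\Omega\|_\infty\prod_{i=0}^m\|f_i\|_2.$$
Apply this to $f_0\chi_Q,f_1\chi_{9Q},\dots,f_m\chi_{9Q}$, and sum over the unit dyadic cubes $Q$. The omitted part of the form involves only $|u|\ge4$, and the integral in \eqref{condA} over that region is $O(2^{-j}\|\Omega\|_1)$. Thus $L^j$ satisfies the hypotheses with $j$ in place of $k$, $A=C\|\Omega\|_\infty$ and $B=2^{-j/(2m)}A$.

Adding the pieces, we find $\kappa>0$, depending only on the exponents, such that
\begin{equation}\label{key}
\|H^\natural[\f]\|_p\lesssim\big(k\|\Omega\|_1+2^{-\kappa k}\|\Omega\|_\infty\big)\prod_i\|f_i\|_{p_i},\qquad k\ge1.
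\end{equation}

For general $\Omega$, normalize so that $\int|\Omega|\log(e+|\Omega|)\le1$. Let $E_0=\{|\Omega|\le2\}$, and let $E_\nu=\{2^\nu<|\Omega|\le2^{\nu+1}\}$ for $\nu\ge1$. The functions $\Omega_\nu=\Omega\chi_{E_\nu}-\int_{E_\nu}\Omega$ have mean zero and add up to $\Omega$. Apply \eqref{key} to $\Omega_\nu$ with $k=\lceil2(\nu+1)/\kappa\rceil$. The constants add up to at most
$$C\sum_{\nu\ge0}\Big((\nu+1)\int_{E_\nu}|\Omega|+2^{-\nu}\Big)\lesssim1.$$
This proves (i).

For (ii), keep this normalization, take $j=1$, and let $|f_i|\le1$ for $i\ge2$. By homogeneity it suffices to show that $|\{H^\natural[\f]>C\}|\lesssim\|f_1\|_1$ for some constant $C$. Let $f_1=g+\sum\beta_Q$ be the Calder\'on--Zygmund decomposition at height $1$. Part (i) with exponents $(2,\infty,\dots,\infty)$ handles $g$. Outside $\bigcup5Q$, the function $H_l[\beta_Q,f_2,\dots,f_m]$ vanishes for $l\le l_Q$. So the bad part is bounded there by $\sum_{s\ge1}W_s$.

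In $W_s$, split $\Omega$ at height $2^{\delta s/2}$. The large values contribute a total $L^1$ norm of at most
$$C\sum_{s\ge1}\int_{\{|\Omega|>2^{\delta s/2}\}}|\Omega|\ \sum_Q\|\beta_Q\|_1\lesssim\|f_1\|_1.$$
By Lemma \ref{bad}, the small values contribute at most $C2^{-\delta s/2}$ outside a set of measure $C2^{-\delta s}\|f_1\|_1$. Summing over $s$ proves (ii).

The limit defining $T_\Omega$ exists everywhere for entries in $C_c^\infty$. By (i) with all $p_i=2m$, it exists almost everywhere for bounded entries with compact support. The general case follows by density from the maximal estimates.
\end{proof}

Neither hypothesis in (i) can be relaxed. Testing on wide modulated bumps shows that the norm of $T_\Omega$ controls $\|\widehat K\|_\infty$. So the linear obstruction \cite{WZ} excludes $L(\log L)^a$ for $a<1$. The examples in \cite{DS} exclude $p<1$, already for $\Omega\in L^q$ with $q$ close to $1$. For bounded kernels the range $p<1$ is available, and its end-points are as follows.

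\begin{theorem}\label{endpoints}
Let $1\le p_1,\dots,p_m\le\infty$ and $p<\infty$. The following are equivalent.
\begin{enumerate}[{\rm (i)}]
\item At most one of the $p_i$ equals $1$.
\item $T^*_\Omega:\prod L^{p_i}\to L^{p,\infty}$ is bounded for every $\Omega\in L^\infty(\Sp)$ of mean zero.
\item $T_\Omega:\prod L^{p_i}\to L^{p,\infty}$ is bounded, on entries in $C_c^\infty$, for every continuous $\Omega$ of mean zero.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (i). Let $p_1$ be the smallest exponent, let $|\Omega|\le1$, and let $|f_i|\le1$ whenever $p_i=\infty$. Put $F=\sum_{p_i<\infty}|f_i|^{p_i}$. It suffices to prove that $|\{H^\natural[\f]>C\}|\lesssim\int F$, since we can then replace each $f_i$ by $\lambda^{-p/p_i}f_i/\|f_i\|_{p_i}$.

Let $\mathcal Q$ consist of the maximal dyadic cubes with $F_Q>1$. Write $f_i=g_i+\beta_i$, where $\beta_i=\sum_Q(f_i-(f_i)_Q)\chi_Q$. Then $|g_i|\lesssim1$, $\int_Q|\beta_i|\lesssim|Q|$ and $\int|g_1|^{2p_1}\lesssim\int F$. Theorem \ref{LlogL}(i), in its form for $H^\natural$, handles $H^\natural[g_1,\dots,g_m]$. It remains to estimate
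$$H^\natural[g_1,\dots,g_{i-1},\beta_i,f_{i+1},\dots,f_m],\qquad1\le i\le m,$$
outside $X=\{MF>1\}\cup\bigcup5Q$, a set of measure $O(\int F)$.

The function $f_1$ is not an entry in any of these terms. So every entry $h$ other than $\beta_i$ satisfies $M(|h|^r)\lesssim1$ off $X$, where $r=\min\{2,p_2,\dots,p_m\}>1$. As before, each term is bounded off $X$ by $\sum_sW_s$. In $W_s$, split each such entry at height $t_s=2^{\delta s/(2m)}$.

Off $X$ we have $M(h\chi_{\{|h|>t_s\}})\lesssim t_s^{1-r}$. By the size of $H$, the parts containing a large factor therefore have $L^1(\R^n\setminus X)$ norm $O(t_s^{1-r}\sum|Q|)$. By Lemma \ref{bad}, the remaining part is $O(2^{-\delta s/2})$ outside a set of measure $O(2^{-\delta s}\sum|Q|)$. Summing over $s$ gives (ii), which clearly implies (iii).

Now suppose that (iii) holds and that $p_1=p_2=1$. For fixed entries in $C_c^\infty$ we have $|T_\Omega(\f)(x)|\le C_{\f}\|\Omega\|_\infty(1+|x|)^{-mn}$. The uniform boundedness principle then gives
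\begin{equation}\label{ubp}
\|T_\Omega(\f)\|_{L^{p,\infty}}\lesssim\|\Omega\|_\infty\prod_i\|f_i\|_{p_i}
\end{equation}
for all continuous $\Omega$ of mean zero. We shall contradict this with a kernel whose cancellation is not seen by lattice points.

Let $N$ be large and $Y=\{1,\dots,N\}^n$. Put
$$X=\{x\in[N/4,3N/4]^n:\dist(x,\Z^n)\ge1/4\}.$$
For $i\ge3$ take $f_i$ smooth, with $\chi_{[0,N]^n}\le f_i\le\chi_{[-N,2N]^n}$. Let $f_1=f_2$ be mollifications of $\sum_{y\in Y}\delta_y$. As the mollification shrinks, $T_\Omega(\f)$ converges uniformly on $X$ to
$$V_\Omega(x)=\sum_{y_1,y_2\in Y}\int K(x-y_1,\dots,x-y_m)\prod_{i\ge3}f_i(y_i)\,dy_i.$$
Thus \eqref{ubp} gives $\|V_\Omega\chi_X\|_{L^{p,\infty}}\lesssim N^{n/p}\|\Omega\|_\infty$.

Let $\alpha$ and $\alpha'$ be the first coordinates of $u_1$ and $u_2$, and let $\Theta(u)=|\alpha-\alpha'|/|u|$. The formula for $V_\Omega$ makes sense on $X$ without cancellation. Each dyadic shell with $C\le|u|\le N/C$ contributes at least a fixed positive amount to $V_\Theta$. Hence
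\begin{equation}\label{logN}
V_\Theta\gtrsim\log N\quad\text{on }X.
\end{equation}

Let $D$ be the set of integers $\prod\pi^{a_\pi}$, where $\pi$ runs over the primes up to $N$ and $N\le a_\pi<N+R$. Every $d\in\{1,\dots,N\}$ divides every element of $D$. Choose $R$ so large that
$$\sum_{d=1}^N\#\big(D\,\triangle\,d^{-1}D\big)\le10^{-3}\,\#D.$$
For $\lambda>0$ define
$$S(t)=(\#D)^{-1/2}\sum_{q\in D}e^{i\lambda\cos2\pi qt},\qquad\omega(t)=\frac{S(t)}{\max\{1,|S(t)|\}}.$$
Put $\Omega^\lambda(u)=\omega\big(\alpha/(\alpha-\alpha')\big)\Theta(u)$, with value $0$ where $\alpha=\alpha'$. This function is continuous on $\Sp$ and bounded by $2$.

A nonconstant trigonometric polynomial maps absolutely continuous measures to absolutely continuous measures. So, by the Riemann--Lebesgue lemma, under any absolutely continuous probability law for $t$, the variables $e^{i\lambda\cos2\pi qt}$, $q\ge1$, converge jointly in law, as $\lambda\to\infty$, to independent uniform variables on the circle. We draw two consequences.

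First, the limit law of $\omega$ is rotation invariant. The image of $\Theta\,d\theta$ under $\alpha/(\alpha-\alpha')$ is absolutely continuous, so $\int_\Sp\Omega^\lambda\to0$.

Second, let $t$ be the first coordinate of a uniformly distributed point $x\in X$. The limit law of $|S(t)|$ has second moment $1$ and fourth moment at most $2$. By the Paley--Zygmund inequality, it gives mass at least $9/32$ to $(1/2,\infty)$. Also, the mean of $\sum_{d\le N}|S(t/d)-S(t)|^2$ has limit at most $10^{-3}$. Hence for large $\lambda$, on a subset $X'\subset X$ with $|X'|\ge|X|/5$,
$$|\omega(t)|\ge\tfrac12,\qquad|\omega(t/d)-\omega(t)|\le\tfrac14\quad(1\le d\le N).$$

In each nonzero term of $V_{\Omega^\lambda}(x)$, the argument of $\omega$ is $\pm(t-j)/d$ with $j\in\Z$ and $1\le d\le N$. Since $d$ divides the elements of $D$, the value of $\omega$ there is $\omega(t/d)$. It follows that $|V_{\Omega^\lambda}|\ge V_\Theta/4$ on $X'$. Subtracting the mean of $\Omega^\lambda$ changes $V_{\Omega^\lambda}$ by $o(1)$, uniformly on $X$, as $\lambda\to\infty$. Since $|X'|\gtrsim N^n$, estimate \eqref{logN} gives $N^{n/p}\log N\lesssim N^{n/p}$, which is false for large $N$. Thus (iii) implies (i).
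\end{proof}

By Theorem \ref{LlogL}(ii), the commutator $[b,T_\Omega]_1(\f)$ is defined almost everywhere for every $b\in L^1_{\rm loc}$ and all bounded entries with compact support. The last theorem concerns its extension from these entries.

\begin{theorem}\label{commutators}
Let $\Omega\in L(\log L)^2(\Sp)$ be nonzero and have mean zero. Let $b\in L^1_{\rm loc}(\R^n)$, $1<p_1,\dots,p_m<\infty$ and $p\ge1$. Then:
\begin{enumerate}[{\rm (i)}]
\item $[b,T_\Omega]_1:\prod L^{p_i}\to L^p$ is bounded if and only if $b\in BMO$.
\item It is compact if and only if $b\in CMO$.
\end{enumerate}
If $n\ge2$ and $1\le a<2$, there are $\Omega\in L(\log L)^a$ of mean zero and $b\in BMO$ for which the commutator is unbounded.
\end{theorem}

\begin{proof}
We begin with sufficiency. Let $b$ be real and bounded, and repeat the proof of Theorem \ref{LlogL}(i) with \eqref{band2} in place of \eqref{band1}. The term $k\|\Omega\|_1$ in \eqref{key} becomes $k^2\|\Omega\|_1$. After letting the interval of scales exhaust $\Z$, we obtain
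\begin{equation}\label{commnorm}
\|[b,T_\Omega]_1\|\lesssim\|\Omega\|_{L(\log L)^2}\|b\|_{BMO}.
\end{equation}
Truncation of the real and imaginary parts of $b$, and Fatou's lemma, extend this to all of $BMO$.

By \eqref{commnorm} and density, it is enough to prove compactness for smooth $\Omega$ and $b\in C_c^\infty$. We argue as in \cite{BT}, with constants depending on $b$ and $\Omega$, and with normalized entries. The commutator of $H_l[\cdot]$ has a continuous kernel with compact support, so it is compact. Since $b$ is Lipschitz, its norm is $O(2^l)$. For $l\ge0$, the inequalities of H\"older and Young give
$$\|b\,H_l[\f]\|_p\lesssim2^{-ln/p},\qquad\|H_l[bf_1,f_2,\dots,f_m]\|_p\lesssim2^{-ln/p_1'}.$$
So the sum over $l$ converges in norm, and $[b,T_\Omega]_1$ is compact.

For necessity we adapt the Lebesgue point argument of Hyt\"onen \cite{Hy}; see also \cite{Oi}. Choose a Lebesgue point of $K$ at which $K\ne0$ and $u_1\ne0$. By homogeneity, a large multiple $z$ of this point satisfies $|z_1|\ge10\sqrt n$ and
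$$\int_{z+[-1,1]^{mn}}|K(u)-K(z)|\,du\le\tfrac16|K(z)|.$$
For a cube $Q$, put $Q_i=Q-\ell(Q)z_i$. Suppose first that $\ell(Q)=1$. For $x\in Q$ and $y\in Q_1$, write
$$\int_{Q_2\times\dots\times Q_m}K(x-y,x-y_2,\dots,x-y_m)\,dy_2\cdots dy_m=K(z)\big(1+r(x,y)\big).$$
Then $\int_{Q_1}|r|\,dy\le\frac16$ for each $x$, and $\int_Q|r|\,dx\le\frac16$ for each $y$. Let $c=b_{Q_1}$, and set
$$\mathcal O=\int_Q|b-c|+\int_{Q_1}|b-c|,\qquad\mathcal N=\sup\Big|\iint(b(y)-b(x))g(x)h(y)\,dx\,dy\Big|,$$
where the supremum is over $|g|\le\chi_Q$ and $|h|\le\chi_{Q_1}$. The choices $h=\chi_{Q_1}$ and $g=\chi_Q$, in turn, show that $\mathcal O\le3\mathcal N$. The bounds on $r$ give
$$\mathcal N\le|K(z)|^{-1}\sup_h\int_Q\big|[b,T_\Omega]_1(h,\chi_{Q_2},\dots,\chi_{Q_m})\big|+\tfrac16\mathcal O.$$
Absorbing the last term and rescaling, we find that for every cube $Q$,
\begin{equation}\label{lower}
O(b,Q)+O(b,Q_1)\le C_\Omega\sup_{\|f_i\|_{p_i}\le1}\big\|\chi_Q\,[b,T_\Omega]_1(\f)\big\|_p.
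\end{equation}
This completes (i).

Suppose that the commutator is compact, and let $P_j$ be as in \eqref{cmo}. Let $Q^j$ be whichever of $P_j$ and $P_j+\ell(P_j)z_1$ is farther from the origin. Then $|Q^j\cap B|\to0$ for every ball $B$. Hence $\|\chi_{Q^j}F\|_p\to0$ uniformly for $F$ in a compact subset of $L^p$. Since $P_j$ is either $Q^j$ or $(Q^j)_1$, estimate \eqref{lower} gives $O(b,P_j)\to0$. Thus $b\in CMO$.

It remains to show that the exponent $2$ is optimal. Let $n\ge2$, write $x=(t,x')\in\R\times\R^{n-1}$, and let $\rho=2^{-k}$ with $k$ large. Put
\begin{gather*}
I=[0,1]\cap\rho\big(\Z+[0,\tfrac14]\big),\qquad I'=[\tfrac12,1]\cap\rho\big(\Z+[\tfrac12,\tfrac34]\big),\\
E=I\times\{|x'|\le2\rho^2\},\qquad F=I'\times\{|x'|\le\rho^2\},\\
V=[-1,2]\times\{|x'|\le2\rho^2\}.
\end{gather*}
Let $d(x)=\dist(x,I\times\{0\})$ and $b=\log^+(\rho/(4d))$. On a cube $Q$ at distance at least $\ell(Q)$ from $I\times\{0\}$, the function $\log d$ varies by $O(1)$. On any other cube, $|x'|\le d(x)\lesssim\ell(Q)$. It follows that $\|b\|_{BMO}\lesssim1$. Moreover, $b=0$ on $F$ and $b\gtrsim k$ on $E$.

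Let $\Omega=\Omega_+-1$, where $\Omega_+$ is the multiple, with integral $1$, of the indicator of the cap of radius $\rho^2$ about $(1,0,\dots,0)\in\Sp$. Then $\|\Omega\|_{L(\log L)^a}\lesssim k^a$. Take $f_1=\chi_E$, and $f_i=\chi_V$ for $i\ge2$.

Fix $x\in F$ and $\theta$ in the cap. For $0<r<1/2$ and $i\ge2$ we have $x-r\theta_i\in V$. Also $x-r\theta_1\in E$ for a fixed proportion of the $r$ in each interval $[2^{-j-1},2^{-j}]$ contained in $[8\rho,1/2]$. So $\Omega_+$ contributes at least $ck^2$ to $[b,T_\Omega]_1(\f)(x)$. The constant $-1$ contributes at most
$$C\int_Eb(y)|x-y|^{-n}\,dy\lesssim k\rho^{2(n-1)}\rho^{1-n}\le k.$$
Since $|E|\approx|F|\approx|V|$, the commutator has norm at least $ck^2$.

For fixed bounded entries with compact support, $(b,\Omega)\mapsto[b,T_\Omega]_1(\f)$ is a continuous bilinear map into $L^p$, by Theorem \ref{LlogL}. If all the commutators were bounded, the uniform boundedness principle would give $\|[b,T_\Omega]_1\|\le C\|b\|_{BMO}\|\Omega\|_{L(\log L)^a}$. This would force $k^2\le Ck^a$ for all large $k$, which is impossible for $a<2$.
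\end{proof}

\end{document}
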